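\documentclass[10pt]{amsart}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{rmk}[definition]{Remark}

\newcommand{\lgw}{\longrightarrow}
\newcommand{\ovl}{\overline}
\newcommand{\wdh}{\widehat}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\k}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ker}{Ker}
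\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}
\title[Hilbert's tenth problem for fields of power series]{Hilbert's tenth problem for fields of power series in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper deals with Hilbert's tenth problem for the field of fractions of a Henselian local domain. The basic example is the field of fractions $\C((x_1,\ldots,x_n))$ of $\C[[x_1,\ldots,x_n]]$. The classical results about this example are the following:

\begin{theorem}\label{known}\cite{A-K}\cite{Ar}\cite{BDLD}\cite{Del}
\begin{itemize}
\item[i)] The first order theory of $\C((x_1))$, with a constant for $x_1$, is decidable.
\item[ii)] There is an algorithm deciding whether a system of polynomial equations with coefficients in $\Z[x_1,\ldots,x_n]$ has a solution in the ring $\C[[x_1,\ldots,x_n]]$.
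\item[iii)] For $n\geq 2$, the first order theory of $\C[[x_1,\ldots,x_n]]$ is undecidable.
\end{itemize}
\end{theorem}

Between ii) and iii) lies the problem of solving equations in the \emph{field} $\C((x_1,\ldots,x_n))$, or equivalently of allowing one inequation in ii). Artin approximation, on which ii) rests, does not answer it, because nothing bounds the order of a denominator. To our knowledge this problem has remained open for every $n\geq 2$.

Much more is known for function fields. Hilbert's tenth problem is undecidable for $\mathbb{R}(T)$ (J.~Denef \cite{De1}), for $\F_q(T)$ with $q$ odd (T.~Pheidas \cite{Ph2}), and for $\C(T_1,T_2)$ and $\Q_p(T)$ with $p$ odd (K.~H.~Kim and F.~W.~Roush \cite{K-R1}, \cite{K-R2}). These results were widely extended in \cite{Ei}, \cite{MB} and \cite{E-S}. The closest to our setting concern function fields over valued fields such as $\C((x))$, see \cite{Dem} and \cite{BDD}. We also mention \cite{P-V}, which treats functions that are globally meromorphic in one of their variables, in a language enriched with an evaluation predicate. These proofs start from a rigid infinite set of solutions, such as a finitely generated Mordell--Weil group or a Frobenius orbit. Over a field of power series such sets are not available, since the implicit function theorem deforms every smooth solution.

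To recover some rigidity we pass to the residue field of the order valuation, which G.~Rond \cite{Ro}, following M.~Spivakovsky \cite{Sp}, also uses in his study of homomorphisms of local algebras in arbitrary characteristic. There a homomorphism is read in this field, that is, through quotients of initial forms, and blowing-ups bring the relevant functions to monomial form. In \cite{Ro} one retains the transcendence degree of the resulting subfield, which gives the geometric rank. In Section \ref{section-residue} we read in this field the points of an elliptic curve $E$, and we retain the injection of residue fields itself. It is a morphism $E\lgw E$, whose class modulo translations is unchanged when the point is deformed.

This is not yet enough, because the residue field is a function field in one variable, and Hilbert's tenth problem is open for $\C(T)$. In Section \ref{section-norm} we introduce a norm equation which is always solvable for certain rational functions, by Hensel's Lemma, and which detects monomial valuations centered at points of the exceptional curve. It allows us to compare the kernels of two of the above morphisms. In Section \ref{section-tenth} we deduce a general criterion for undecidability (Theorem \ref{criterion}). Its first consequence, given in Section \ref{section-cases}, is the answer to the problem above:\\

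\textbf{Corollary \ref{series}.}
\textit{Let $\k$ be any field and let $n\geq 2$. Hilbert's tenth problem for $\k((x_1,\ldots,x_n))$ with coefficients in $\Z[x_1,x_2]$ is undecidable.}\\

The same holds for the field of germs of meromorphic functions at the origin of $\C^n$, and for the field of fractions of $\Z_p[[T]]$. In fact neither regularity, nor excellence, nor any hypothesis on the characteristic or the residue field is needed. This is our main result:\\

\textbf{Theorem \ref{main}.}
\textit{Let $K$ be the field of fractions of a Henselian Noetherian local domain of dimension at least $2$. There exist $x,z\in K$ such that Hilbert's tenth problem for $K$ with coefficients in $\Z[x,z]$ is undecidable.}\\

By Theorem \ref{known} i) the hypothesis on the dimension cannot be removed. Parameters are necessary too, since a system with integer coefficients has a solution in $\C((x_1,x_2))$ if and only if it has one in $\C$.

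Several tools are borrowed from the function field case. The twisted elliptic curve comes from \cite{De1}. The use of norm forms to express integrality goes back to J.~Robinson and R.~Rumely \cite{Ru}. Obtaining multiplication from divisibility in a group of rank two is the idea of \cite{K-R1}. The arithmetic with powers of $p$ in Steps 4 and 5 of Section \ref{section-tenth} adapts arguments of Denef \cite{De2} and Pheidas \cite{Ph1} to a quaternion order.

Our method needs both an exceptional curve and the Henselian property. It says nothing about $\C(T)$ or $\F_p((T))$, and we do not know whether Theorem \ref{main} holds for all Noetherian domains of dimension at least $2$.

\subsection{Terminology}
The maximal ideal of a local ring $R$ is denoted by $\m_R$. Let $A$ be the subring of a field $K$ generated by finitely many given elements. \emph{Hilbert's tenth problem for $K$ with coefficients in $A$} asks for an algorithm deciding whether a finite system of polynomial equations over $A$ has a solution in $K$. The coefficients are given as integer polynomials in the generators. A subset of $K^n$ is \emph{Diophantine} over $A$ if it is a projection of the set of solutions of such a system. Diophantine sets are stable under finite unions, finite intersections and projections, and $K\setminus\{0\}$ is Diophantine. For standard facts on elliptic curves we refer to \cite{Si}.

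\section{The residue field of the order valuation}\label{section-residue}

\begin{definition}\label{frame}
A \emph{frame} for a field $K$ consists of data $(R,x,\Lambda,\pi,s)$ such that:
\begin{itemize}
\item[i)] $R\subset K$ is a Henselian local domain of residue characteristic $p\geq 0$, and $x\in\m_R$ satisfies $p\in xR$.
\item[ii)] $\Lambda$ is a regular local ring of dimension $2$ whose residue field $\kappa$ has characteristic $p$. The field $L:=\Frac(\Lambda)$ contains $K$, and $\pi,s\in K$ form a regular system of parameters of $\Lambda$.
\item[iii)] $x/\pi^e$ is a unit of $\Lambda$ for some integer $e\geq1$.
\end{itemize}
\end{definition}

The example to keep in mind is $R=\Lambda=\k[[x_1,x_2]]$, with $x=\pi=x_1$ and $s=x_2$. Until the end of Section \ref{section-tenth} we fix a field $K$ with a frame and we set $z:=s/\pi$. Diophantine will mean Diophantine over $\Z[x,z]$.

We choose a Weierstrass equation $F(X,Y)=0$ with integer coefficients, defining a curve $E$ with origin $o$, as follows. We put $\cO:=\End(E_{\ovl\kappa})$.
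\begin{itemize}
\item If $p=0$, the equation is $Y^2+Y=X^3-X$. Its invariant $j=110592/37$ is not an integer, so $\cO=\Z$. The point $Q:=(0,0)$ has infinite order.
\item If $p>0$, the equation reduces to an elliptic curve over $\F_p$ whose Frobenius endomorphism $\Pi$ satisfies $\Pi^2=-p$. Such a curve exists for every $p$ \cite[Theorem 4.1]{Wa}. It is supersingular, so $\cO$ is an order in a definite quaternion algebra over $\Q$.
\end{itemize}
In both cases the discriminant is a unit of $\Lambda$.

For every integer $r\neq0$, the division polynomials provide $f_r,h_r\in\Z[T]$, with $f_r$ monic of degree $r^2$ and $\deg h_r<r^2$, having the following property. For a point $\Phi\neq o$, one has $r\Phi\neq o$ if and only if $h_r(X(\Phi))\neq0$, and then
$$X(r\Phi)=f_r(X(\Phi))/h_r(X(\Phi)).$$
If $p>0$ and $q$ is a power of $p$, then $X\circ[q]=X^{q^2}$ on $E_{\F_p}$. Comparing degrees, we get
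\begin{equation}\label{frob}
f_q\equiv T^{q^2},\qquad h_q\equiv 1\pmod p.
\end{equation}

The ring $\Lambda[z]$ is a chart of the blowing-up of $\m_\Lambda$, and $\Lambda[z]/(\pi)=\kappa[z]$. Its localization at $(\pi)$ is the ring of the $\m_\Lambda$-adic valuation, with residue field $\kappa(z)$. The polynomial $F(z,Y)$ is irreducible over $\kappa(z)$, hence over $L$. Let $W$ be one of its roots, and set
$$K':=K(W),\qquad L':=L(W),\qquad \cA:=\Lambda[z,W],\qquad P:=(z,W)\in E(K').$$
The extension $L'/L$ is separable of degree $2$, and its nontrivial automorphism $\sigma$ satisfies $\sigma P=-P$. Writing $K'=K\oplus KW$, we may speak of Diophantine sets of elements of $K'$ or of points of $E(K')$. The graphs of $\sigma$ and of the group law are Diophantine, and so is $E(K)$.

The ring $\cA/(\pi)$ is the coordinate ring of $E_\kappa\setminus\{o\}$. Thus $\cA_{(\pi)}$ is the ring of a discrete valuation $v$ of $L'$, with $v(x)=e$ and with residue field $\kappa(E)$. For a closed point $\xi\neq o$ of $E_\kappa$, let $\cA_\xi$ be the corresponding localization of $\cA$. Since $\cA_\xi/(\pi)$ is a discrete valuation ring, $\cA_\xi$ is regular of dimension $2$.

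\begin{definition}
Reduction at $v$ is a group homomorphism $E(L')\lgw E(\kappa(E))$. We view the image of $\Phi$ as a morphism $\ovl\Phi:E_\kappa\lgw E_\kappa$, and we call it the \emph{initial morphism} of $\Phi$.
\end{definition}

For instance $\ovl P$ is the identity. The next lemma shows that $\ovl\Phi$ controls $\Phi$ not only at $v$, but at every valuation centered at a point $\xi$.

\begin{lemma}\label{extension}
Let $\Phi\in E(L')$ and let $\xi\neq o$ be a closed point of $E_\kappa$. Then $\Phi\in E(\cA_\xi)$. Moreover, if $\Phi\neq o$:
\begin{itemize}
\item[i)] If $\ovl\Phi(\xi)\neq o$, then $X(\Phi)\in\cA_\xi$.
\item[ii)] If $\ovl\Phi(\xi)=o$ and $\ovl\Phi$ is nonconstant and separable, there is $\eta$ such that $(\pi,\eta)$ is a regular system of parameters of $\cA_\xi$ and $\eta^2X(\Phi)$ is a unit of $\cA_\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
The ring $B:=\cA_\xi$ is factorial, so $\Phi$ has homogeneous coordinates in $B$ without common factor. Assume that none of them is a unit. They generate an $\m_B$-primary ideal, whose blowing-up is a closed subscheme of $E_B$ with a one-dimensional closed fiber. This fiber is therefore the whole curve $E_{\kappa(\xi)}$.

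Take a valuation of $L'$ centered at the generic point of this curve. It dominates $B$, and its residue field contains $\kappa(\xi)(E)$. By a theorem of Abhyankar \cite{Ab}, if a valuation dominates a two-dimensional regular local ring and has a transcendental residue extension, then its residue field is a rational function field in one variable over a finite extension of the residue field of the ring. This is absurd, as a curve of genus one is not dominated by a line. Hence $\Phi\in E(B)$, and its reduction modulo $\pi$ is the germ of $\ovl\Phi$ at $\xi$.

Assertion i) is now clear. In case ii) put $\eta:=X(\Phi)/Y(\Phi)\in\m_B$. The Weierstrass equation shows that $\eta^2X(\Phi)$ is a unit. Since $\ovl\Phi$ is \'etale and $X/Y$ is a local parameter at $o$, the class of $\eta$ is a uniformizer of $B/(\pi)$.
\end{proof}

\begin{lemma}\label{group}
\begin{itemize}
\item[i)] If $C\in E(K)$, then $\ovl C$ is constant.
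\item[ii)] There is a Diophantine subgroup $\cG$ of $E(K')$ containing $P$ such that $\ovl\Phi\in\cO$ for every $\Phi\in\cG$.
\end{itemize}
\end{lemma}

\begin{proof}
If $C\in E(K)$, then $\ovl C$ is defined over $\kappa(z)$. So it factors through a line and is constant.

Let $\cG_0:=\{\Phi\in E(K')\ /\ \sigma\Phi=-\Phi\}$. For $\Phi\in\cG_0$ write $\ovl\Phi=\phi+c$, where $\phi$ is an endomorphism and $c\in E(\kappa)$. As $\sigma$ induces $[-1]$ on $E_\kappa$, we have $\ovl{\sigma\Phi}=-\phi+c$, whence $2c=o$. Since $P\in\cG_0$, the set $\cG:=2\cG_0\cup(2\cG_0+P)$ is a subgroup with the required properties.
\end{proof}

\section{A norm equation}\label{section-norm}
We fix an odd prime $\ell\neq p$ not dividing $e$. Then $\ell$ is invertible in $R$, and $x$ is not an $\ell$-th power in $L'$. Let $\theta^\ell=x$, and let $N\in\Z[x][c_0,\ldots,c_{\ell-1}]$ be the norm of $c_0+c_1\theta+\cdots+c_{\ell-1}\theta^{\ell-1}$.

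\begin{definition}
For $u,g\in K'$, we say that $D(u,g)$ holds if there exist $c_0,\ldots,c_{\ell-1}\in K'$ such that
$$1+x\,u^{\ell-1}(u-1)\,g^\ell=N(c_0,\ldots,c_{\ell-1}).$$
\end{definition}

We give a sufficient condition for $D(u,g)$, then a necessary one. The first is the only place where $R$ needs to be Henselian.

\begin{prop}\label{positive}
Let $A,B\in R[T]$ with $B\equiv1$ modulo $\m_RR[T]$. Let $u\in K'$ be such that $B(u)\neq0$. Then $D(u,A(u)/B(u))$ holds.
\end{prop}

\begin{proof}
We may assume that $A\neq0$. Let $K_0:=\Frac(R)$, and write $A=HA_1$ and $B=HB_1$ with $A_1,B_1$ coprime in $K_0[T]$. Set
$$G:=B^\ell+xT^{\ell-1}(T-1)A^\ell,\qquad G_1:=B_1^\ell+xT^{\ell-1}(T-1)A_1^\ell,$$
so that $G=H^\ell G_1$. It is enough to show that $G_1$ is the norm of an element of $K_0(\theta)[T]$. Indeed, we may then substitute $u$ for $T$ and divide by $B_1(u)^\ell$.

Let $\rho$ be a root of $G_1$ in an algebraic closure of $K_0$. It is a root of $G$, and $G\equiv1$ modulo $\m_RR[T]$. So $\rho\neq0$, and $1/\rho$ is a root of a monic polynomial whose other coefficients lie in $\m_R$. The domain $R[1/\rho]$ is finite over $R$, hence local and Henselian, and $1/\rho$ belongs to its maximal ideal. Therefore $1-1/\rho$ is a nonzero $\ell$-th power in $K_0(\rho)$. We have $A_1(\rho)\neq0$, since otherwise $B_1(\rho)$ would vanish too. Thus
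$$x=-\frac{B_1(\rho)^\ell}{\rho^\ell\,(1-1/\rho)\,A_1(\rho)^\ell}$$
is an $\ell$-th power in $K_0(\rho)$, and $K_0(\theta)$ embeds in $K_0(\rho)$.

It follows that the minimal polynomial of $\rho$ over $K_0$ is the norm of its minimal polynomial over $K_0(\theta)$. This remains true after dividing both by their values at $0$. So every irreducible factor of $G_1$, normalized to take the value $1$ at $0$, is a norm. Since $G_1(0)=B_1(0)^\ell$ is also a norm, so is $G_1$.
\end{proof}

\begin{prop}\label{negative}
Let $\nu$ be a valuation of $L'$ with values in $\Z$ such that $\nu(x)$ is positive and prime to $\ell$. Let $u\in K'$ be such that $\nu(u)=0$ and the residue of $u^{\ell-1}(u-1)$ is not an $\ell$-th power. If $D(u,g)$ holds, then $\nu(xg)>0$.
\end{prop}

\begin{proof}
Assume that $\nu(xg)\leq0$ and set $h:=xu^{\ell-1}(u-1)g^\ell$. Then $\nu(h)=\nu(x)+\ell\nu(g)$ is negative. Write $1+h=N(c_0,\ldots,c_{\ell-1})$.

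The valuation $\nu$ extends uniquely to $L'(\theta)$, and the nonzero terms $c_i\theta^i$ have distinct values. If $c_i\theta^i$ has the least value, then $1+h=x^ic_i^\ell(1+\varepsilon)$ with $\nu(\varepsilon)>0$. Comparing values modulo $\ell$ gives $i=1$. Hence $u^{\ell-1}(u-1)$ has the same residue as $(c_1/g)^\ell$, a contradiction.
\end{proof}

\subsection{Multiples of a point}
Let $\Phi,\Psi\in E(K')$. We say that $\Div(\Phi,\Psi)$ holds if these points are different from $o$, have nonzero $X$-coordinates, and satisfy
$$D\left(\frac1{xX(\Phi)},\ \frac1{xX(\Psi)}\right).$$
This is a Diophantine condition.

\begin{prop}\label{div}
Assume that $\ovl\Phi$ is nonconstant.
\begin{itemize}
\item[i)] $\Div(\Phi,r\Phi)$ holds for every integer $r\neq0$.
\item[ii)] If $\ovl\Phi$ is separable and $\Div(\Phi,\Psi)$ holds, then $\ovl\Psi(\xi)=o$ for every closed point $\xi\neq o$ such that $\ovl\Phi(\xi)=o$.
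\end{itemize}
\end{prop}

\begin{proof}
i) The initial morphisms of $\Phi$ and $r\Phi$ are nonconstant, so these points differ from $o$ and have nonzero $X$-coordinates. Put $u:=1/(xX(\Phi))$ and
$$A(T):=x^{-1}(xT)^{r^2}h_r\big(1/(xT)\big),\qquad B(T):=(xT)^{r^2}f_r\big(1/(xT)\big).$$
Since $\deg h_r<r^2$ and $f_r$ is monic of degree $r^2$, we have $A,B\in R[T]$ and $B\equiv1$ modulo $x$. Moreover $B(u)\neq0$ and $A(u)/B(u)=1/(xX(r\Phi))$. We conclude by Proposition \ref{positive}.

ii) Assume that $\ovl\Phi(\xi)=o$ and $\ovl\Psi(\xi)\neq o$. Let $\eta$ be given by Lemma \ref{extension} ii). Then $u:=1/(xX(\Phi))$ is the product of the monomial $\eta^2/\pi^e$ and a unit of $\cA_\xi$.

Let $\nu$ be the monomial valuation of $\cA_\xi$ with $\nu(\pi)=2$ and $\nu(\eta)=e$. We have $\nu(u)=0$, and $\nu(x)=2e$ is prime to $\ell$. Put $d:=\gcd(2,e)$. The residue field of $\nu$ is the rational function field $\kappa(\xi)(\omega)$, where $\omega$ is the residue of $\eta^{2/d}/\pi^{e/d}$. The residue of $u$ is $\lambda\omega^d$ for some $\lambda\in\kappa(\xi)^*$. So the residue of $u^{\ell-1}(u-1)$ vanishes to order $d(\ell-1)$ at $\omega=0$, and it is not an $\ell$-th power.

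Proposition \ref{negative} gives $\nu(1/X(\Psi))>0$. But $X(\Psi)\in\cA_\xi$ by Lemma \ref{extension} i), a contradiction.
\end{proof}

\subsection{Multiplication by powers of $p$}
Here we assume that $p>0$. We say that $\Fr(\Phi,\Psi)$ holds if $\Phi,\Psi\neq o$ and if, for $\lambda=0$ and for $\lambda=1$, there exist $w_\lambda,g_\lambda\in K'$ such that
\begin{equation}\label{fr}
X(\Psi)-\lambda=(X(\Phi)-\lambda)\,w_\lambda^\ell+xg_\lambda\quad\text{ and }\quad D(X(\Phi),g_\lambda).
\end{equation}
This is again a Diophantine condition.

\begin{prop}\label{power}
Assume that $\phi:=\ovl\Phi$ is a nonzero separable endomorphism.
\begin{itemize}
\item[i)] $\Fr(\Phi,q\Phi)$ holds for every power $q$ of $p$ such that $q\equiv1$ modulo $\ell$.
\item[ii)] If $\Fr(\Phi,\Psi)$ holds and $\psi:=\ovl\Psi$ is a nonzero endomorphism, then $\psi=\varepsilon\Pi^j\phi$ for some $\varepsilon\in\cO^*$ and some $j\geq0$.
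\end{itemize}
\end{prop}

\begin{proof}
Put $u:=X(\Phi)$.

i) Take $w_\lambda:=(u-\lambda)^{(q^2-1)/\ell}$. By \eqref{frob}, the polynomial $f_q-\big(\lambda+(T-\lambda)^{q^2}\big)h_q$ lies in $p\Z[T]$. As $p\in xR$, it equals $xA_\lambda$ for some $A_\lambda\in R[T]$. The equality in \eqref{fr} then holds with $g_\lambda:=A_\lambda(u)/h_q(u)$. Since $h_q\equiv1$ modulo $p$, Proposition \ref{positive} gives $D(u,g_\lambda)$.

ii) The residue of $u$ at $v$ is $X\circ\phi$, whose zeros have order $1$ or $2$. So the residue of $u^{\ell-1}(u-1)$ is not an $\ell$-th power, and $v(xg_\lambda)>0$ by Proposition \ref{negative}. Reducing \eqref{fr} at $v$, we see that
$$\frac{X\circ\psi}{X\circ\phi}\quad\text{ and }\quad\frac{X\circ\psi-1}{X\circ\phi-1}$$
are $\ell$-th powers in $\kappa(E)$.

Suppose that at some point of $E(\ovl\kappa)$ exactly one of the functions $X\circ\phi$, $X\circ\psi$ has a pole. The order of this pole is twice a power of $p$, so it is prime to $\ell$. If $f$ denotes the other function, then $f$ or $f-1$ has order zero at this point. Hence one of the two quotients above has order prime to $\ell$, which is absurd.

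Thus $\phi$ and $\psi$ have the same kernel in $E(\ovl\kappa)$. Since $\phi$ is separable, $\psi=\chi\phi$ for some $\chi\in\cO$, and $\chi$ is injective on $E(\ovl\kappa)$. So $\chi$ is purely inseparable, that is, $\chi=\varepsilon\Pi^j$.
\end{proof}

\section{Hilbert's tenth problem}\label{section-tenth}
We can now state the criterion from which all our results follow.

\begin{theorem}\label{criterion}
Let $K$ be a field with a frame $(R,x,\Lambda,\pi,s)$. Then Hilbert's tenth problem for $K$ with coefficients in $\Z[x,s/\pi]$ is undecidable.
\end{theorem}

A point of $\cG$ is far from being determined by its initial morphism, and we will not define $\Z P$ inside $\cG$. The following weaker notion is sufficient.

\begin{definition}
Let $S\subset\Z^n$ and $S'\subset\cO^n$. The pair $(S,S')$ is \emph{representable} if there is a Diophantine set $\mathcal S\subset\cG^n$ such that:
\begin{itemize}
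\item[i)] $(m_1P,\ldots,m_nP)\in\mathcal S$ for every $(m_1,\ldots,m_n)\in S$,
\item[ii)] $(\ovl\Phi_1,\ldots,\ovl\Phi_n)\in S'$ for every $(\Phi_1,\ldots,\Phi_n)\in\mathcal S$.
\end{itemize}
\end{definition}

Consider an affine linear equation with integer coefficients. Its sets of solutions in $\Z$ and in $\cO$ form a representable pair: we impose the same equation in $\cG$, with $1$ replaced by $P$. Representable pairs are stable under intersections, projections and affine substitutions with integer coefficients, when these operations are applied to both members. In particular we may impose congruences modulo a fixed integer.

\subsection{Proof of Theorem \ref{criterion}}
Let $\Sigma:=\{(a,a^2)\ /\ a\in\Z\}$.\\

\textbf{Step 1:} It is enough to prove that $(\Sigma,\Sigma)$ is representable.

Indeed, using $2ab=(a+b)^2-a^2-b^2$ and new unknowns, any polynomial equation over $\Z$ is effectively transformed into a system of linear equations and conditions $(a,b)\in\Sigma$. We may assume that each unknown occurs in a condition of the second kind. We replace the unknowns by points of $\cG$, and $\Sigma$ by a fixed Diophantine set representing it.

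This produces, effectively, a system of equations over $\Z[x,z]$. An integer solution gives a solution of the new system in $K$. Conversely, the initial morphisms of a solution in $K$ form an integer solution. The result then follows from the undecidability of Hilbert's tenth problem for $\Z$ \cite{Ma}.\\

\textbf{Step 2:} Assume that $p=0$, so that $\cO=\Z$.

For $A,B\in\cG$ put $\Phi:=2A+P$ and $\Psi:=4B+P$. Consider the condition that there exist $C,C'\in E(K)$ such that
$$\Div(P-Q,\Phi-C),\qquad \Div(P-C,\Phi-C'),\qquad \Div(P-Q,\Psi-C').$$
Suppose first that $A=aP$ and $B=(a^2+a)P$, and put $m:=2a+1$. The condition holds with $C=mQ$ and $C'=m^2Q$, by Proposition \ref{div} i), because
$$\Phi-C=m(P-Q),\qquad\Phi-C'=m(P-C),\qquad\Psi-C'=m^2(P-Q).$$

Conversely assume that the condition holds. Put $a:=\ovl A$, $b:=\ovl B$ and $m:=2a+1$. By Lemma \ref{group}, $\ovl C$ and $\ovl{C'}$ are constant. So the initial morphisms of $P-Q$ and $P-C$ are translations, taking the value $o$ at $Q$ and at $\ovl C$ respectively. We apply Proposition \ref{div} ii) three times. The first relation gives $\ovl C=mQ$, which differs from $o$ since $m$ is odd. The second gives $\ovl{C'}=m\ovl C$, and the third gives $\ovl{C'}=(4b+1)Q$. As $Q$ has infinite order, $4b+1=m^2$, that is, $b=a^2+a$.

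A linear substitution now shows that $(\Sigma,\Sigma)$ is representable.\\

From now on we assume that $p>0$. We denote by $\alpha\longmapsto\wdh\alpha$ the conjugation of $\cO$, whose fixed ring is $\cO\cap\Q=\Z$. We put $|\alpha|:=\sqrt{\deg\alpha}$. This is a multiplicative Euclidean norm, invariant under conjugation, and $|\alpha|\geq1$ for $\alpha\neq0$. An element of $1+p\cO$ is nonzero and separable, since it fixes the invariant differential.\\

\textbf{Step 3:} We construct two representable pairs.

By Proposition \ref{div}, the condition $\Div(pA+P,B)$ represents the pair
$$S_1:=\{(a,b)\ /\ b\neq0,\ b\in\Z(pa+1)\},\qquad S_1':=\{(\alpha,\beta)\ /\ \beta\in\cO(p\alpha+1)\}.$$
Here we use that an endomorphism vanishing on the kernel of a separable isogeny factors through it.

The set $(\cO^*\cup\cO^*\Pi)\setminus\Z$ is finite, and $\cO/\Z$ is a free abelian group. So there is a positive multiple $M$ of $\ell$, prime to $p$, such that no element of this set lies in $\Z+M\cO$. Let $\cP$ be the set of integers $\pm p^i$, $i\geq 0$, that are congruent to $1$ modulo $M$. Let $\cP_+$ be the set of its positive elements. We claim that the pair
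$$S_2:=\{(m,qm)\ /\ m\in1+pM\Z,\ q\in\cP_+\},\qquad S_2':=\{(\phi,q\phi)\ /\ \phi\in1+pM\cO,\ q\in\cP\}$$
is represented by the conditions $\Phi\in P+pM\cG$, $\Psi\in P+M\cG$ and $\Fr(\Phi,\Psi)$.

These conditions hold on $S_2$ by Proposition \ref{power} i). Conversely, if they hold, then $\ovl\Psi=\chi\ovl\Phi$ with $\chi=\varepsilon\Pi^j$, by Proposition \ref{power} ii). Moreover $\chi\equiv1$ modulo $M\cO$. Since $\Pi^2=-p$, we have $\chi=p^i\alpha$ with $\alpha\in\cO^*\cup\cO^*\Pi$. As $p$ is invertible modulo $M$, we get $\alpha\in\Z+M\cO$. Hence $\alpha\in\Z$ by the choice of $M$. So $\alpha=\pm1$ and $\chi\in\cP$.\\

\textbf{Step 4:} The following pair is representable:
$$S_3:=\{(q,c,qc)\ /\ q\in\cP_+,\ c\in\Z\},\qquad S_3':=\{(q,c,qc)\ /\ q\in\cP,\ c\in\cO\}.$$

Given unknowns $(q,c,c')$, put
$$\phi_j:=1+pM(c+j),\qquad\psi_j:=q+pM(c'+jq).$$
We impose the relation $(S_2,S_2')$ on $(1,q)$, and on $(\phi_j,\psi_j)$ for $j\in\{0,1,p,p+1\}$. These conditions are satisfied on $S_3$.

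Conversely, consider a solution in $\cO$. Then $q\in\cP$, and $\psi_j=q_j\phi_j$ with $q_j\in\cP$. For $\alpha\in\cO\setminus\{0\}$, let $\ord(\alpha)$ be the largest $i$ such that $\alpha\in p^i\cO$. We have $\ord(\psi_j)=\ord(q_j)$, because $\phi_j\notin p\cO$.

Since $\psi_1-\psi_0=pMq$, there is $j\in\{0,1\}$ with $\ord(\psi_j)\leq\ord(pMq)$. The difference $\psi_{j+p}-\psi_j=p^2Mq$ has strictly larger order, so $\ord(q_{j+p})=\ord(q_j)$. Both integers are congruent to $1$ modulo $M\geq3$, hence $q_{j+p}=q_j$. It follows that
$$p^2Mq=\psi_{j+p}-\psi_j=q_j(\phi_{j+p}-\phi_j)=p^2Mq_j.$$
So $q_j=q$, and the equality $\psi_j=q\phi_j$ reads $c'=qc$.\\

\textbf{Step 5:} We represent $(\Sigma,\Sigma)$.

Given unknowns $(a,b)$, we require the existence of $q,t,r,c,d,h_0,h_1,h_2$ such that $(a,q-1)$ and $(b,q-1)$ satisfy the relation $(S_1,S_1')$, and such that
\begin{gather*}
q=ph_0,\qquad t=q\cdot(q\cdot q),\qquad t\cdot c-c=r-1,\qquad t\cdot d-d=r\cdot c-c,\\
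a-c=t\cdot h_1-h_1,\qquad b-d=t\cdot h_2-h_2.
\end{gather*}
Each product written with a dot is expressed by $(S_3,S_3')$, using a new unknown.

Let $a\in\Z$ and $b=a^2$. Choose a power $q>1$ of $p$ congruent to $1$ modulo $M(pa+1)(pb+1)$, and put $t:=q^3$. Choose $n\geq1$ congruent to $a$ modulo $t-1$. Put
$$r:=t^n,\qquad c:=1+t+\cdots+t^{n-1},\qquad d:=c^2.$$
Then $q,t,r\in\cP_+$. We have $c\equiv a$ and $d\equiv b$ modulo $t-1$, so all the conditions are satisfied in $\Z$.

Conversely, consider a solution in $\cO$. Then $q,t,r\in\cP$, with $t=q^3$, and $|q|\geq2$ because $q\in p\cO$. Hence $c=(r-1)/(t-1)$ lies in $\cO\cap\Q=\Z$, and $d=c^2$. As $q-1$ is a nonzero element of $\cO(pa+1)$, we have $|pa+1|\leq|q|+1$. So $|a|\leq|q|$, and in the same way $|b|\leq|q|$. Since $a\equiv c$ and $b\equiv c^2$ modulo $(t-1)\cO$, the elements $a-\wdh a$ and $b-a^2$ belong to $(t-1)\cO$. Their norms are at most
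$$|q|^2+|q|<|q|^3-1\leq|t-1|.$$
So both are zero, which means that $a\in\Z$ and $b=a^2$. This proves the theorem.\hfill$\Box$

\section{Two particular cases}\label{section-cases}
\subsection{The regular case}
For regular rings a frame can be written down explicitly.

\begin{prop}\label{regular}
Let $R$ be a Henselian regular local ring of residue characteristic $p\geq0$. Let $x_1,x_2$ be part of a regular system of parameters of $R$, with $p\in x_1R$. Then Hilbert's tenth problem for $\Frac(R)$ with coefficients in $\Z[x_1,x_2]$ is undecidable.
\end{prop}

\begin{proof}
The data $(R,x_1,R_{(x_1,x_2)},x_1,x_2)$ form a frame, with $e=1$. We apply Theorem \ref{criterion} and clear the powers of $x_1$ from the denominators.
\end{proof}

The condition $p\in x_1R$ is automatic if $R$ contains a field. So the proposition applies to rings of formal, convergent or algebraic power series in at least two variables. It also applies to $\Z_p[[T]]$, with $x_1=p$ and $x_2=T$. In particular:

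\begin{corollary}\label{series}
Let $\k$ be any field and let $n\geq2$. Hilbert's tenth problem for $\k((x_1,\ldots,x_n))$ with coefficients in $\Z[x_1,x_2]$ is undecidable.
\end{corollary}

By homogenizing, we see that Theorem \ref{known} ii) becomes false as soon as one unknown is required to be nonzero:

\begin{corollary}
Let $\k$ be any field and let $n\geq2$. No algorithm decides whether a system of polynomial equations over $\Z[x_1,x_2]$ has a solution in $\k[[x_1,\ldots,x_n]]$ whose first coordinate is nonzero.
\end{corollary}

\begin{rmk}
Let $R$ be a Henselian discrete valuation ring with uniformizer $x$. Then $(R,x,R[T]_{(x,T)},x,T)$ is a frame for $\Frac(R)(T)$. So Theorem \ref{criterion} also gives a common proof of the known results for $\C((x))(T)$ and $\Q_p(T)$ quoted in the introduction.
\end{rmk}

\subsection{The Noetherian case}
For an arbitrary Noetherian local domain, we obtain $\Lambda$ by blowing up the completion.

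\begin{lemma}\label{model}
Let $R$ be a Noetherian local domain of dimension $n\geq2$, let $K:=\Frac(R)$, and let $x\in\m_R$ be nonzero. There is a two-dimensional regular local ring $\Lambda$ containing and dominating $R$, with a regular system of parameters $\pi,s\in K$, such that $x/\pi^e$ is a unit of $\Lambda$ for some $e\geq1$.
\end{lemma}

\begin{proof}
Let $R'$ be the quotient of $\wdh R$ by a minimal prime such that $\dim(R')=n$. By flatness, $R$ injects into $R'$. Let $\cY$ be the normalized blowing-up of the maximal ideal of $R'$. It is of finite type over $R'$, since $R'$ is excellent. Its closed fiber is the support of a Cartier divisor, and has an irreducible component $H$ of dimension $n-1\geq1$. We view $H$ as an integral scheme of finite type over $\k:=R/\m_R$.

The local ring $V$ of $\cY$ at the generic point of $H$ is a discrete valuation ring dominating $R'$. Let $e\geq 1$ be the value of $x$. As $R$ is dense in $R'$, the field $K$ is dense in $\Frac(R')$ for the topology defined by $V$. So we can find a uniformizer $\pi\in K$ of $V$, and elements $t_1,\ldots,t_m\in K\cap V$ whose residues $\ovl t_i$ generate $\k(H)$ over $\k$.

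Choose an affine open subset $U$ of $\cY$, meeting $H$, so small that:
\begin{itemize}
\item $\pi$ and the $t_i$ are regular on $U$, and $\pi$ generates the ideal of $H\cap U$;
\item $x/\pi^e$ is a unit on $U$;
\item $H\cap U$ is regular, and $H\cap U\lgw\Spec\k[\ovl t_1,\ldots,\ovl t_m]$ is an open immersion.
\end{itemize}
Let $\Lambda$ be the local ring of $\cY$ at a point of codimension one of $H\cap U$. Then $\Lambda/(\pi)$ is a discrete valuation ring and a localization of $\k[\ovl t_1,\ldots,\ovl t_m]$. So it has a uniformizer which is the class of some $s\in R[t_1,\ldots,t_m]\subset K$. Hence $\Lambda$ is regular of dimension $2$, with parameters $\pi,s$.
\end{proof}

\begin{theorem}\label{main}
Let $K$ be the field of fractions of a Henselian Noetherian local domain of dimension at least $2$. There exist $x,z\in K$ such that Hilbert's tenth problem for $K$ with coefficients in $\Z[x,z]$ is undecidable.
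\end{theorem}

\begin{proof}
Let $R$ be the domain and let $p$ be its residue characteristic. If $p\neq0$ in $R$, we take $x:=p$. Otherwise we take for $x$ any nonzero element of $\m_R$. In both cases $p\in xR$. Lemma \ref{model} completes $(R,x)$ to a frame, and Theorem \ref{criterion} applies with $z=s/\pi$.
\end{proof}

\end{document}
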